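# The Chen–Yang volume conjecture holds for almost all hyperbolic 3-manifolds with geodesic boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the compact orientable hyperbolic 3-manifolds with nonempty totally geodesic boundary that have an ideal triangulation with at most $n$ tetrahedra. We prove that all but a proportion $O(1/n)$ of them satisfy the Chen–Yang volume conjecture. We also prove the conjecture for every manifold with an ideal triangulation whose edge valences exceed a universal constant. For geodesic boundary, the conjecture was previously known only for one-edge triangulations.

## 1. Introduction

All manifolds are compact, connected and orientable. For odd $r$, let $TV_r(M)$ be the Turaev–Viro invariant at $q=e^{2\pi i/r}$. Chen and Yang [CY] conjectured that every hyperbolic $M$ with totally geodesic boundary satisfies
$$\lim_{r\to\infty}\frac{2\pi}{r}\log|TV_r(M)|=\operatorname{Vol}(M).\tag{CY}$$

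**Previous results.** Yang [Y] proved a relative version for sufficiently small cone angles, which does not reach the angle $2\pi$ needed for (CY). The first examples with geodesic boundary are due to Meng, Wu and Yang [MWY]. They prove (CY), and identify the leading coefficient, when $M$ has an ideal triangulation with exactly one edge. These manifolds have density zero (see §7). Related results for closed manifolds concern long or large-volume fillings of fundamental shadow links [F1, F2].

**New results.** Let $\mathcal H_n$ be the set of homeomorphism types of hyperbolic manifolds with nonempty geodesic boundary that have an ideal triangulation with at most $n$ tetrahedra.

**Theorem A.** *The proportion of elements of $\mathcal H_n$ satisfying (CY) is $1-O(1/n)$.*

This follows from a local combinatorial criterion. A *slot* is one of the six edges of a tetrahedron before gluing, and the *valence* of an edge is its number of slots. Given $N$, call an edge a *hub* if its valence is less than $N$. Call a tetrahedron *ordinary* if it contains no hub. For a non-hub edge $e$, let $t_e$ and $w_e$ be its numbers of slots in ordinary and non-ordinary tetrahedra. An ideal triangulation is *$(N,K)$-sparse* if:

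- all valences are at least 3;
- hubs occupy at most one slot of each tetrahedron;
- $t_e\ge Kw_e$ for every non-hub edge $e$.

**Theorem B.** *There are universal constants $N,K$ such that every $M$ with an $(N,K)$-sparse ideal triangulation is hyperbolic with geodesic boundary and satisfies*
$$|TV_r(M)|=C_M\,r^{3\chi(M)/2}\,e^{\frac r{2\pi}\operatorname{Vol}(M)}\big(1+O(1/r)\big),\qquad C_M>0.$$
*In particular, this holds whenever all valences are at least $N$, whatever the number of edges.*

It also follows that the random manifolds of Petri and Raimbault [PR] satisfy (CY) with probability tending to 1. Hyperbolicity was already known for those manifolds, and for large valence [CFMP, FGH].

We do not prove (CY) for every manifold, and we do not compute $N$, $K$ or $C_M$.

**Method.** We follow the approach of Heard, Pervova and Petronio [HPP, Proposition 2.1], which goes back to [FMP]. A gluing of polyhedra with large valences is realized by truncated polyhedra with small angles. It is then the Kojima decomposition, so different gluings give different manifolds. We use this realization to locate the saddle point of the state sum, and the uniqueness to count homeomorphism types.

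The largest terms of the state sum have growth rate $nv_8$, where $v_8$ is the volume of the regular ideal octahedron. The excess $nv_8-\operatorname{Vol}(M)$ is unbounded under our hypotheses and must cancel. As in [MWY], the cancellation comes from a reflection symmetry of the $6j$-symbol. There are two main new steps. Proposition 7 sums out the edges of small valence. The expansion in §6 charges each error only to nearby edges, which makes $N$ and $K$ universal.

**Notation.** Put $h=2\pi/r$. We write $X\preceq\varphi$ if $|X|\le e^{(\varphi+o(1))/h}$ uniformly as $r\to\infty$. We write $\Lambda$ for the Lobachevsky function on $\mathbb R$, and also for its holomorphic extension from $(0,\pi)$ to the strip $0<\operatorname{Re}u<\pi$. Thus $v_8=8\Lambda(\pi/4)$.

## 2. The state sum

Let $[m]=\sin(hm)/\sin h$ and $\{m\}!=\prod_{j=1}^m2\sin(hj)$. Colour the edges of a tetrahedron by $a_1,\dots,a_6\in\{0,2,\dots,r-3\}$. Let $T_1,\dots,T_4$ be the half-sums over the faces $(123),(156),(246),(345)$. Let $Q_1,Q_2,Q_3$ be the half-sums over $(1245),(1346),(2356)$, and put $Q_4=r-2$.

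A face with colours $a,b,c$ and half-sum $T$ gives four numbers $T-a$, $T-b$, $T-c$, $r-2-T$. The four faces together give the sixteen numbers $Q_j-T_i$, and each face uses every $i$ and every $j$ once. The colouring is *admissible* if all sixteen are nonnegative.

By the definition of $TV_r$ and [DKY, Theorem 2.9], with $b_2=\dim H_2(M;\mathbb Z_2)$,
$$TV_r(M)=2^{b_2}\sum\ \prod_{\rm edges}[a_e+1]\prod_{\rm faces}\frac{(-1)^T[T-a]![T-b]![T-c]!}{[T+1]!}\prod_{\rm tet}\sum_z\frac{(-1)^z[z+1]!}{\prod_{i\le4}[z-T_i]!\prod_{j\le3}[Q_j-z]!},$$
where the outer sum is over admissible even colourings. Define
$$W=\prod_{i,j=1}^4\big(\{Q_j-T_i\}!\big)^{1/2}\sum_{z=\max T_i}^{\min Q_j}\frac1{\prod_{i=1}^4\{z-T_i\}!\prod_{j=1}^4\{Q_j-z\}!},$$
and put $W=0$ for inadmissible colours. We fix one square root of each factorial, positive when possible.

Put $\theta_e=h(a_e+1)-\pi$. These numbers are the points in $(-\pi,\pi)$ of $\mathbb L=h(2\mathbb Z+1)-\pi$. Suppose there are $n$ tetrahedra and $\nu$ edges. The identities $[m]![r-1-m]!=(-1)^m[r-1]!$ and $|\{r-1\}!|=r$ give
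$$|TV_r(M)|=2^{b_2}\Big(\frac{h\sin h}\pi\Big)^n(\sin h)^{-\nu}|Z|,\qquad Z=\sum_\theta\prod_{\rm edges}\sin\theta_e\prod_{\rm tet}W.\tag{1}$$

Define $\tau_i$ and $\eta_1,\eta_2,\eta_3$ from $\theta_1,\dots,\theta_6$ by the same half-sums as $T_i$ and $Q_1,Q_2,Q_3$, and put $\eta_4=0$. Set
$$u_i=\tfrac\pi4+\xi-\tau_i,\qquad v_j=\tfrac\pi4-\xi+\eta_j,$$
$$\Phi(\theta,\xi)=\sum_i\Lambda(u_i)+\sum_j\Lambda(v_j)-\tfrac12\sum_{i,j}\Lambda(u_i+v_j).$$
With $hz=\xi+7(\pi-h)/4$ we have
$$h(z-T_i+\tfrac12)=u_i+\tfrac h4,\quad h(Q_j-z+\tfrac12)=v_j+\tfrac h4,\quad h(Q_j-T_i+\tfrac12)=u_i+v_j.$$
Since $\log|\{m\}!|=-\Lambda(hm)/h+O(\log r)$ for $0\le m<r$ [BDKY, Lemma 3.1], admissible colours satisfy
$$W\preceq\Phi^*(\theta):=\max\{\Phi(\theta,\xi):\xi\in\mathbb R,\ \text{all }u_i,v_j\ge0\}.\tag{2}$$

## 3. Analytic tools

**The double sine function.** Let $S(u)=S_b(u/(\pi b)+b/2)$, where $S_b$ is the double sine function and $b^2=2/r$. We use the following standard facts (see [MWY, §2.3]). The function $S$ is holomorphic and zero-free on $0<\operatorname{Re}u<\pi$, and positive on $(0,\pi)$. It satisfies
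$$S(u+\tfrac h2)=2\sin u\;S(u-\tfrac h2),\qquad S(u)S(\pi-u)=1,\qquad \log S(u)=-\Lambda(u)/h+O(h),$$
the last locally uniformly on the strip.

Hence $\{x\}!:=S(h(x+\frac12))/S(\frac h2)$ extends the factorial. The function $G=1/S$ is holomorphic on $\operatorname{Re}u<\pi$, and $1/\{x\}!$ vanishes at negative integers.

Define a continuous function on $\mathbb C$ by
$$L(x+iy)=(\tfrac\pi2-x)|y|+\tfrac12\sum_{p\ge1}p^{-2}e^{-2p|y|}\sin2px.$$
It equals $\operatorname{Re}\Lambda$ on the strip, and $\partial_xL(u)=-\log|2\sin u|$. We have
$$G(u)\preceq L(u)\quad\text{on compact subsets of }\operatorname{Re}u<\pi.\tag{3}$$
To see this, write $G(u)=G(u+ph)\prod_{j<p}2\sin(u+(j+\frac12)h)$ with $u+ph$ well inside the strip. Bound $\log|2\sin|$ above by the continuous function $\max(\log|2\sin|,-R)$, pass from Riemann sums to integrals, and let $R\to\infty$.

**Two auxiliary functions.** Put $g(v)=2\Lambda(\frac\pi4+v)+2\Lambda(\frac\pi4-v)$. It is even, $g''(0)=-4$, and $\operatorname{Re}g''<0$ on $|\operatorname{Re}v|<\pi/4$. For all $v=x+iy$,
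$$2L(\tfrac\pi4+v)+2L(\tfrac\pi4-v)=\pi|y|+\psi(v),\qquad \psi(v)=2\sum_{p\ge1}\frac{\sin(p\pi/2)}{p^2}e^{-2p|y|}\cos2px.$$
The function $\psi$ has these properties.

- It is even in $x$ and in $y$, and $\psi(v+\frac\pi2)=-\psi(v)$. So it vanishes on $x=\pm\frac\pi4$.
- $\psi(iy)=2\int_0^{e^{-2|y|}}\frac{\arctan s}s\,ds$ is positive and decreases to 0 as $|y|\to\infty$.
- $\psi(x+iy)<\psi(iy)$ for $x\notin\pi\mathbb Z$. Indeed, $\partial_x\psi=2\log|\sin(\frac\pi4-v)/\sin(\frac\pi4+v)|<0$ for $0<x<\frac\pi2$.

**Laplace's method.** We use the following standard form. Let $P$ be a compact set of parameters and $R\subset\mathbb R^d$ a box with 0 in its interior. Let $F_h(p,x)=e^{\varphi/h}(a+O(h))$ uniformly on a complex neighbourhood of $P\times R$, with $F_h,\varphi,a$ holomorphic. Suppose that for $p\in P$ we have $\partial_x\varphi(p,0)=0$ and $a(p,0)\ne0$, and that $\operatorname{Re}\varphi(p,\cdot)$ has negative definite Hessian on $R$. Then, uniformly for complex $p$ near $P$,
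$$\int_RF_h\,dx=h^{d/2}e^{\varphi_c(p)/h}\big(b(p)+O(h)\big).$$
Here $\varphi_c(p)$ is the value at the critical point near 0, and $b$ is holomorphic and zero-free.

## 4. One tetrahedron

For complex $\theta$ with all $\operatorname{Re}(u_i+v_j)\in(0,\pi)$, put
$$f_h(\theta,\xi)=\prod_{i,j}S(u_i+v_j)^{1/2}\prod_iG(u_i+\tfrac h4)\prod_jG(v_j+\tfrac h4).$$
Call $\theta$ *terminating* if $m=Q_4-T_4$ is an integer. This is a condition on $\theta_3+\theta_4+\theta_5$ alone. For terminating $\theta$ define
$$J_h(\theta)=\sum_{p=0}^mf_h(\theta,\xi_p),\qquad \xi_p=-\tfrac\pi4+\tau_4+h(p+\tfrac14).$$
At points of $\mathbb L^6$ in this domain we have $J_h=W$, because the extra terms vanish.

Let $\sigma_j$ change the sign of $\theta_j$. The next lemma is a version, for complex colours, of the reflection formula of [MWY, Theorem 3.1].

**Lemma 1.** *For terminating $\theta$ such that both sides are defined, $J_h(\sigma_1\theta)=J_h(\theta)$.*

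*Proof.* By continuity we may take $\theta$ generic among terminating points. Put $(x)_p=\prod_{j<p}2\sin h(x+j)$ and
$$F=(e)_m(f)_m\sum_{p=0}^m\frac{(-m)_p(a)_p(b)_p(c)_p}{(1)_p(d)_p(e)_p(f)_p}.$$
Sears' transformation [GR, (III.15)], with base $e^{2ih}$, says the following. If $d+e+f\equiv a+b+c+1-m\pmod r$, then $F$ is unchanged by
$$(b,c,e,f)\mapsto(d-c,\ d-b,\ a+1-m-f,\ a+1-m-e).\tag{4}$$
The hypothesis holds for
$$(a,b,c)=(T_4-Q_3,\ T_4-Q_1,\ T_4-Q_2),\qquad(d,e,f)=(T_4-T_3+1,\ T_4-T_1+1,\ T_4-T_2+1).$$
The reflection $\sigma_1$ is $a_1\mapsto r-2-a_1$. It fixes $m,a,d$. It acts on $b,c,e,f$ by (4) followed by four shifts by $\pm r/2$, and the signs caused by these shifts cancel in pairs. So $F$ is even in $\theta_1$.

Expanding the factorials gives
$$J_h=\frac F{\{m\}!\{-a\}!\{d-1\}!}\cdot\frac{\prod_{i,j}(\{Q_j-T_i\}!)^{1/2}}{\{Q_1-T_4\}!\{Q_2-T_4\}!\{Q_4-T_1\}!\{Q_4-T_2\}!}.$$
Since $S(u)S(\pi-u)=1$, the second fraction is a factor independent of $\theta_1$ times
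$$\prod_{\pm,\pm}S\Big(\frac{\pi+\theta_3\pm\theta_2\pm\theta_1}2\Big)^{1/2}\prod_{\pm,\pm}S\Big(\frac{\pi+\theta_5\pm\theta_6\pm\theta_1}2\Big)^{1/2}.$$
This is even in $\theta_1$. ∎

Let $\mathbf e=(1,0,0,0,0,0)$ and $\Sigma=\{iy\mathbf e:0\le y\le3\}$. Let $\Omega\subset\mathbb C^6$ be the set of points within a small distance of $\Sigma$. We will shrink it finitely many times.

We have $\Phi(t\mathbf e,\xi)=g(\xi)+g(\xi-t/2)$, which is critical at $\xi=t/4$. Laplace's method gives, on $\Omega$,
$$I_h(\theta):=\frac1h\int_{-\pi/8}^{\pi/8}f_h(\theta,\tfrac{\theta_1}4+x)\,dx=h^{-1/2}e^{V(\theta)/h}\big(b(\theta)+O(h)\big),\tag{5}$$
where $V$ is the critical value of $\Phi$ and $b$ is zero-free. In particular,
$$V(t\mathbf e)=2g(t/4)=v_8-\tfrac14t^2+O(t^4),\qquad V(iy\mathbf e)=\tfrac\pi2y+2\psi(iy/4)\quad(0\le y\le3).\tag{6}$$
The functions $f_h$ and $\Phi$ are invariant under tetrahedral permutations of $\theta$. Hence so is $V$ near 0, and $\nabla V(0)=0$.

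For $t=x+iy$ with $|x|\le\pi$ and $0\le y\le3$, let $\mu(t)$ be the supremum of $\psi(\xi)+\psi(\xi-t/2)$ over
$$\{|\operatorname{Re}\xi|\le\tfrac\pi4,\ \operatorname{Im}\xi=\tfrac y4\}\ \cup\ \{\operatorname{Re}\xi=\pm\tfrac\pi4,\ \operatorname{Im}\xi\le\tfrac y4\}.$$
On the two rays this sum is at most $\psi(iy/4)$. The properties of $\psi$ show that $\mu$ is continuous and nonnegative, and that
$$\mu(x+iy)<2\psi(iy/4)\ \text{ for }x\ne0,\qquad\mu(\pm\pi+iy)=0.\tag{7}$$

**Lemma 2.**

*(a) Let $\rho<\pi$ and $\varepsilon>0$. Suppose $\theta$ is terminating, $\theta_1=x+iy$ with $|x|\le\rho$ and $0\le y\le3$, and $\theta_2,\dots,\theta_6$ are sufficiently small. Then $J_h\preceq\frac\pi2y+\mu(\theta_1)+\varepsilon$.*

*(b) There is $c>0$ such that $J_h-I_h\preceq\operatorname{Re}V-c$ at the terminating points of $\Omega$.*

*Proof.* By the residue theorem,
$$J_h=\frac1h\oint f_h\,k_h\,d\xi,\qquad k_h(\xi)=\big(e^{2\pi i(\xi-\xi_0)/h}-1\big)^{-1}.$$
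We integrate over a rectangle with vertical sides through $\xi_0-\frac h2$ and $\xi_m+\frac h2$, bottom at a large fixed depth, and top at height at least $h$. On it, $|k_h|\le2\min(1,e^{2\pi\operatorname{Im}\xi/h})$.

By (3), the integrand is $\preceq$ a continuous function of $(\theta,\xi)$. For $\theta=t\mathbf e$ with $t=x+iy$, and for $\operatorname{Im}\xi\le y/2$, this function equals
$$\tfrac\pi2y+\psi(\xi)+\psi(\xi-t/2).$$
On the bottom side the $\psi$ terms are as small as we like. Placing the top at height $y/4+h$ proves (a), by continuity.

For (b), we compute the bounding exponents at $\theta=iy\mathbf e$, with the top at height $y/4+\omega$ for a small fixed $\omega>0$. The bottom and the vertical sides have exponent strictly less than $V$.

On the top, $f_h$ has exponent at most
$$g(i(\tfrac y4+\omega))+g(i(\tfrac y4-\omega))=V+O(\omega^2),$$
and $k_h=-1+O(e^{-2\pi\omega/h})$. So replacing $k_h$ by $-1$ causes an error of exponent less than $V$.

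Now push the top down to height $y/4$, keeping its endpoints fixed. Outside the segment defining $I_h$, the exponent is again less than $V$. By continuity and compactness, these strict inequalities persist uniformly for $\theta$ near $\Sigma$. ∎

A related "weak reflection symmetry", due to Meng, Wu, Yang and Yang, is mentioned in [MWY, §3]. We prove the form we need.

**Lemma 3.** *For some $c>0$, we have $I_h\circ\sigma_j=I_h\cdot(1+O(e^{-c/h}))$ and $V\circ\sigma_j=V$. This holds near 0 for all $j$, and on $\Omega$ for $j\ge2$.*

*Proof.* Let $D=I_h\circ\sigma_1-I_h$. On the polydisc of small radius $\delta$ we have $|V-v_8|\le C\delta^2$, so $D\preceq v_8+C\delta^2$. At terminating points, Lemmas 1 and 2(b) give $D\preceq v_8+C\delta^2-c'$, with $c'>0$ independent of $\delta$.

Fix $\theta$ with all $|\theta_j|\le\delta/100$, and regard $D$ as a function of its fourth variable. The terminating values of that variable form a horizontal progression of step $2h$. Choose $p=\lfloor\delta/(20h)\rfloor$ consecutive ones in the disc of radius $\delta/10$, and interpolate $D$ there.

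The absolute values of the Lagrange basis polynomials at $\theta_4$ sum to at most
$$\sum_{j=0}^{p-1}\frac{(\delta/5)^{p-1}}{(2h)^{p-1}j!\,(p-1-j)!}=\frac{(\delta/(5h))^{p-1}}{(p-1)!}\le e^{\delta/(5h)}.$$
Hermite's integral formula on the circle of radius $\delta$ bounds the remainder by $2(2/9)^p\sup|D|$. Thus
$$D(\theta)\preceq v_8+C\delta^2-\min(c'-\delta/5,\ \delta/20).$$
For small $\delta$ this exponent is below $v_8-C\delta^2$. By (5), this proves the claim about $I_h$ near 0 for $j=1$.

A tetrahedral permutation changes $I_h$ only by moving the endpoints of its contour near $\pm\pi/8$, where $\operatorname{Re}\Phi$ is bounded strictly below $v_8$. So the claim holds near 0 for every $j$. Then (5) forces $\operatorname{Re}(V\circ\sigma_j-V)=0$ near 0, and hence $V\circ\sigma_j=V$ there.

For $j\ge2$ this identity extends to the connected set $\Omega$. The holomorphic functions $I_h\circ\sigma_j/I_h-1$ are therefore uniformly bounded on $\Omega$ and exponentially small near 0. By repeated use of Hadamard's three-circles theorem, they are exponentially small on compact subsets of $\Omega$. Shrink $\Omega$. ∎

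The next lemma is a strict form of [BDKY, Theorem 1.2]. The proof follows their scheme.

**Lemma 4.** *We have $W\preceq v_8$. For each $\delta>0$ there is $c>0$ such that $W\preceq v_8-c$ whenever some $|\theta_j|\ge\delta$.*

*Proof.* By (2) and compactness, it suffices to show $\Phi^*(\theta)\le v_8$, with equality only at $\theta=0$.

Each face $f$ determines four of the numbers $u_i+v_j$, say $s_1,\dots,s_4\ge0$. Their sum is $2\pi$. Put $N_f=\sum_p\Lambda(s_p)$ and $\Xi=\sum\Lambda(u_i)+\sum\Lambda(v_j)$, so that $\Phi=\Xi-\frac12\sum_fN_f$.

*Step 1: $\Xi-N_f\le v_8$, with equality only if $\theta=0$.* The left side is a sum of four terms $\Lambda(u)+\Lambda(v)-\Lambda(s)$ with $s=u+v$. Each is the signed volume of an ideal tetrahedron, so it is at most $3\Lambda(\pi/3)$. If $s\le\pi$, it is at most $2\Lambda(\frac{\pi-s}2)$, and for $0<s<\pi$ equality requires $u=v$. This bound is strictly concave in $s$.

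If all $s_p\le\pi$, the total is thus at most $v_8$. Equality forces all $u_i=v_j=\pi/4$, hence $\theta=0$. If some $s_p>\pi$, the other three sum to less than $\pi$, and the total is at most $9\Lambda(\pi/3)<v_8$.

*Step 2: $N_f\ge0$ if the product of the three $\theta$'s on $f$ is at most 0.* Changing two signs preserves $N_f$, so we may take these $\theta$'s to be $-t_1,-t_2,-t_3$ with $t_i\in[0,\pi]$. Then $N_f=0$ at $t_1=0$ and at $t_1=\pi$, and
$$\frac{\partial N_f}{\partial t_1}=\frac12\log\left|\frac{\cos t_1+\cos(t_2-t_3)}{\cos t_1+\cos(t_2+t_3)}\right|.$$
This has the sign of $(\cos t_1+\cos t_2\cos t_3)\sin t_2\sin t_3$. So $N_f$ first increases and then decreases.

*Step 3.* Suppose two faces have product at most 0, and let $f,f'$ be the other two. Then $\Phi\le\frac12(\Xi-N_f)+\frac12(\Xi-N_{f'})$, and Step 1 applies.

Otherwise all four face products are positive, since their product is $\prod\theta_j^2$. Then $\theta$ lies in the polytope $P$ defined by $|\theta_a|+|\theta_b|+|\theta_c|\le\pi$ for each face $(abc)$.

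In the interior of $P$, all $u_i+v_j$ lie in $(0,\pi)$. So $\partial_\xi^2\Phi=-\sum_i(\cot u_i+\cot v_i)<0$, and $\partial_\xi\Phi$ runs from $+\infty$ to $-\infty$. Hence $\Phi^*$ is real analytic there and equals $V$ near 0. It is also continuous on $P$. By Lemma 3, $\Phi^*\circ\sigma_1=\Phi^*$ on $P$. The point $\sigma_1\theta$ has two negative face products, which is the previous case. ∎

**Lemma 5.** *If $l\in\mathbb R_{>0}^6$ and $il\in\Omega$, there is a truncated hyperbolic tetrahedron with edge lengths $l$. Its dihedral angles $\alpha_j$ satisfy*
$$V(il)=\operatorname{Vol}+\tfrac12\sum_j\alpha_jl_j,\qquad\frac{\partial}{\partial l_j}V(il)=\frac{\alpha_j}2,\qquad\alpha_j\ge c\,l_j\tag{8}$$
*for a constant $c>0$.*

*Proof.* The vertex Gram matrix $\mathcal G$ has diagonal entries 1 and off-diagonal entries $-\cosh l_j$. At $l=y\mathbf e$ its determinant is $-8(1+\cosh y)$. So nearby it has signature $(3,1)$ and defines a truncated tetrahedron (see [LY]).

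Jacobi's identity gives $\sin^2\alpha_j=-\det\mathcal G\,\sinh^2l_j/(DD')$, where $D,D'$ are the principal minors of the two faces at edge $j$. This gives the inequality.

For small $l$, the first equality is the covolume formula of Belletti and Yang [BY, Theorem 3.5], as stated in [Y, §3]. Their potential $U$ satisfies $U(\pi+\theta,\frac{7\pi}4+\xi)=2\pi^2+2i\Phi(\theta,\xi)$, and the formula says that its critical value at $\theta=il$ is $2\pi^2+2i(\operatorname{Vol}+\frac12\sum\alpha_jl_j)$. The equality extends by analytic continuation. The second equality follows from Schläfli's formula. ∎

## 5. Blocks

Let $\gamma(\rho,y)$ be the polygonal path $\rho\to\rho+iy\to-\rho+iy\to-\rho$.

**Lemma 6.** *Let $0<\rho\in h\mathbb Z$ and fix $y>0$. Let $F$ be odd and holomorphic near the rectangle $|\operatorname{Re}t|\le\rho$, $|\operatorname{Im}t|\le y$. Then*
$$\sum_{t\in\mathbb L,\ |t|<\rho}F(t)=\pm\frac i{2h}\int_{\gamma(\rho,y)}\frac{F(t)\,dt}{\cos(\pi t/h)},$$
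*with a sign depending only on $r$. The kernel $1/\cos(\pi t/h)$ is $O(e^{-\pi\operatorname{Im}t/h})$ on the path. Near the top side it equals $2e^{i\pi t/h}(1+O(h))$.*

*Proof.* Since $r$ is odd, $h(\mathbb Z+\frac12)$ is the disjoint union of $\mathbb L$ and $-\mathbb L$, and $\sin(\pi t/h)$ is a constant $\pm1$ on $\mathbb L$. So the sum equals $\pm\frac12\sum\sin(\pi t/h)F(t)$, taken over $h(\mathbb Z+\frac12)\cap(-\rho,\rho)$. Apply the residue theorem on the rectangle. Its upper and lower halves contribute equally because $F$ is odd. The kernel estimates are immediate. ∎

A *block* is either a tetrahedron or a *$k$-wheel*, meaning $k\ge3$ tetrahedra glued cyclically around a central edge. The *variables* of a block are attached to its non-central edges: six for a tetrahedron and $3k$ for a wheel. The weight $W_B$ of a tetrahedron is $W$. The weight of a wheel is
$$W_B(\theta)=\sum_{t\in\mathbb L,\ |t|<\pi}\sin t\prod_{s=1}^kW(t,\theta^{(s)}),$$
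where $\theta^{(s)}$ lists the other five variables of the $s$-th tetrahedron. Put $p_B=\frac12$ for a tetrahedron and $p_B=\frac{k+1}2$ for a $k$-wheel.

**Proposition 7.** *For each type of block $B$ there are $c>0$, a polydisc about 0, and holomorphic functions $A_{B,h},V_B,b_B$ on it with the following properties.*

1. *$A_{B,h}$ and $V_B$ are even in each variable, $b_B$ is zero-free, and $A_{B,h}=\pm h^{-p_B}e^{V_B/h}(b_B+O(h))$.*
2. *$W_B-A_{B,h}\preceq V_B(0)-c$ at lattice points of the polydisc.*
3. *For positive $l$ with $il$ in the polydisc, $B$ is realized by truncated tetrahedra with non-central edge lengths $l$, and with angle $2\pi$ at the central edge if there is one. Formulas (8) hold for $V_B$, where $\alpha_j$ is the total angle of $B$ at edge $j$.*
4. *$\operatorname{Re}V_B(x+iy)$ has negative definite Hessian in $x$ and is at most $V_B(iy)$. Also $\alpha_j=l_j\beta_j(l)$, with $\beta_j$ continuous and positive for $l\ge0$. For a tetrahedron, $\operatorname{Re}V_B(x+iy)\le V_B(iy)-\frac18|x|^2$ and $\beta_j\ge\frac12$.*

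*Proof.* For a tetrahedron, take $V_B=V$ and let $A_{B,h}$ be the average of $I_h$ over all sign changes. Lemmas 2(b), 3 and 5 give properties 1–3.

For a wheel, (6) gives $\frac d{dy}V(iy\mathbf e)=\arctan\sinh(y/2)$. So $kV(t\mathbf e)+i\pi t$ is critical at $t=i\lambda$, where $\sinh(\lambda/2)=\tan(\pi/k)$. Note that $0<\lambda<3$. The critical value is
$$m_k=(\tfrac k2-1)\pi\lambda+2k\psi(i\lambda/4)>0.$$
Fix $\omega>0$ so small that $(x+i\lambda)\mathbf e\in\Omega$ for $|x|\le\omega$. Next take $\rho<\pi$ close to $\pi$, rounded to $h\mathbb Z$. Finally take the polydisc small.

At $\theta=\pm\pi\mathbf e$, the constraints in (2) force all $u_i,v_j$ into $\frac\pi2\mathbb Z$, so $\Phi^*=0$. By compactness, the terms of $W_B$ with $|t|>\rho$ have exponent less than $m_k$.

In the remaining terms $W=J_h$. The function $\sin t\prod_sJ_h(t,\theta^{(s)})$ is odd by Lemma 1, so Lemma 6 turns their sum into an integral over $\gamma(\rho,\lambda)$. By Lemma 2(a), the integrand is
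$$\preceq(\tfrac k2-1)\pi\operatorname{Im}t+k\mu(t)+k\varepsilon.$$
By (7), for small $\varepsilon$ this exponent is uniformly less than $m_k$ outside the segment $i\lambda+[-\omega,\omega]$.

On that segment, replace each $J_h$ by the average of $I_h$ over sign changes of its last five variables. By Lemmas 2(b) and 3, the error again has exponent less than $m_k$. Let $A_{B,h}$ be the resulting integral over the segment, including the factor $\pm i/(2h)$.

Laplace's method now gives properties 1 and 2. Here $V_B(\theta)$ is the critical value of $\sum_sV(t,\theta^{(s)})+i\pi t$ near $t=i\lambda$, and $V_B(0)=m_k$.

For $\theta=il$, the real function $y\mapsto\sum_sV(iy,il^{(s)})-\pi y$ has a nondegenerate critical point near $\lambda$. By uniqueness, it is the critical point just used. By (8), criticality means that the angles at the central edge sum to $2\pi$. Summing (8) over the tetrahedra gives property 3.

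For either type of block, evenness and $\alpha_j\ge cl_j$ give
$$V_B(\theta)=V_B(0)-\sum_j\kappa_j\theta_j^2+O(|\theta|^4),\qquad\kappa_j>0.$$
Thus $\beta_j(0)=4\kappa_j$. For a tetrahedron, $\kappa_j=\frac14$ by (6). Since $V_B$ is real at imaginary points, the $x$-gradient of $\operatorname{Re}V_B(x+iy)$ vanishes at $x=0$. Property 4 follows after shrinking the polydisc. ∎

## 6. Proof of Theorem B

### The constants

Choose $\delta_0$ so that Proposition 7 holds for a tetrahedron on the polydisc of radius $2\delta_0$. Choose $c_0>0$ that works in property 2, and in Lemma 4 with $\delta=\delta_0/2$. Put $\gamma_0=\min(\delta_0^2/32,\ c_0/12)$. Choose $N\ge40$ with
$$4\pi/N\le\delta_0,\qquad24\pi^2/N\le c_0/4,\qquad\gamma_0N\ge2.$$

Next choose $\delta_1\le\delta_0$ and $c_1>0$ so that Proposition 7 holds with radius $2\delta_1$ and constant $c_1$ for all $k$-wheels with $k<N$. By Lemma 4, there is $C_1>0$ such that these wheels satisfy $W_B\preceq V_B(0)-c_1+C_1$ for all colours. Put $\gamma_1=\min(\delta_1^2/32,\ c_0/12)$. Choose $K\ge N$ with
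$$4\pi/K\le\delta_1,\qquad12\pi^2N/K\le c_1/2,\qquad\gamma_1K\ge C_1+2.$$

Now fix an $(N,K)$-sparse triangulation. Its tetrahedra are partitioned into blocks: the ordinary tetrahedra, and one wheel around each hub. Let $E$ be the set of non-hub edges. Then
$$Z=\sum_{(\theta_e)_{e\in E}}\ \prod_{e\in E}\sin\theta_e\prod_BW_B(\theta_B),$$
where $\theta_B$ lists the variables of $B$, possibly with repetitions.

Put $(\delta_e,\gamma_e)=(\delta_0,\gamma_0)$ if $w_e=0$, and $(\delta_1,\gamma_1)$ otherwise. In both cases,
$$t_e\ge N,\qquad4\pi/t_e\le\delta_e,\qquad\gamma_et_e\ge C_1w_e+2.\tag{9}$$

### The hyperbolic structure

For $l\in\prod_e[0,\delta_e]$, let $\beta_e(l)$ be the sum of the $\beta_j$ over all occurrences of $e$ in blocks. Then $\beta_e\ge t_e/2$. By (9), the map $l\mapsto(2\pi/\beta_e(l))_e$ sends the box into itself. Brouwer's theorem gives a fixed point $l$, and $0<l_e\le4\pi/t_e$.

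At this point every edge has total angle $2\pi$. Paired hexagons are isometric, since they have the same three edge lengths. So the blocks glue to a hyperbolic structure on $M$ with geodesic boundary.

By property 3, the function
$$H(\theta)=\sum_BV_B(\theta_B)+i\pi\sum_{e\in E}\theta_e$$
is critical at $il$, and $H(il)=\operatorname{Vol}(M)$.

### The expansion

Choose $\rho_e\in h\mathbb Z\cap[\delta_e/2,\delta_e]$. Split $Z$ according to the set $X=\{e:|\theta_e|>\rho_e\}$ and the colours on $X$. Call a block *forced* if it is

- an ordinary tetrahedron with an edge $e\in X$ such that $|\theta_e|\ge\delta_0/2$, or
- a wheel with an edge in $X$.

The variables of every other block lie in its polydisc. For each such block write $W_B=A_{B,h}+(W_B-A_{B,h})$, and expand the product. In a resulting term, call a block *good* if it contributes $A_{B,h}$, and *bad* otherwise. In particular, forced blocks are bad.

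Fix also the colours of all edges of bad blocks. Each remaining variable $\theta_e$ ranges independently over $\mathbb L\cap(-\rho_e,\rho_e)$ and occurs only in good blocks. The summand is therefore odd and holomorphic in it. Apply Lemma 6 to each such variable, with the path $\gamma(\rho_e,l_e)$.

This writes $Z$ as a sum of polynomially many (in $r$) integrals, with polynomially bounded coefficients.

Consider a point $\theta=x+iy$ in one of these integrals, with $y_e=0$ for fixed colours. Let $Y=\{e:|x_e|\ge\rho_e\}$, so that $X\subset Y$. Let $n_0$ and $n_1$ be the numbers of bad ordinary tetrahedra and bad wheels.

Since angles are positive and $0\le y\le l$, property 3 gives $V_B(0)\le V_B(iy_B)\le V_B(il_B)$. There are at most $\sum_{e\in Y}w_e$ forced wheels. Hence the integrand is $\preceq\operatorname{Vol}(M)+\mathcal E$, where
$$\mathcal E=\pi\sum_{e:\,y_e<l_e}l_e-\frac18\sum_{B\text{ good ordinary}}|x_B|^2-c_0n_0-c_1n_1+C_1\sum_{e\in Y}w_e.$$

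If $y_e<l_e$, then $e$ belongs to $Y$ or to a bad block. Every edge has $\pi l_e\le4\pi^2/N\le1$. A wheel has fewer than $3N$ variables, each with $\pi l_e\le4\pi^2/K$. Therefore
$$\pi\sum_{e:\,y_e<l_e}l_e\le|Y|+\frac{c_0}4n_0+\frac{c_1}2n_1.$$

Next, each slot of an edge $e\in Y$ in a good ordinary tetrahedron contributes at least $\delta_e^2/32$ to $\frac18\sum|x_B|^2$. Assign $c_0/12$ to each slot of a bad ordinary tetrahedron. By (9),
$$\frac18\sum_{B\text{ good ordinary}}|x_B|^2+\frac{c_0}2n_0\ \ge\ \sum_{e\in Y}\gamma_et_e\ \ge\ \sum_{e\in Y}(C_1w_e+2).$$
Combining these bounds,
$$\mathcal E\le-|Y|-\frac{c_0}4n_0-\frac{c_1}2n_1.$$
So every contribution is exponentially smaller than $e^{\operatorname{Vol}(M)/h}$, except the one in which $Y$ is empty and all blocks are good.

### The main term

In that contribution, every variable lies on the top side of its path. Up to a factor of modulus 1, it equals
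$$h^{-|E|-\sum p_B}\int_{|x_e|<\rho_e}e^{H(x+il)/h}\Big(\prod_{e\in E}\sin(x_e+il_e)\prod_Bb_B+O(h)\Big)\,dx.$$
The phase is critical at $x=0$, and its real part has negative definite Hessian. So we may restrict to the fixed box $|x_e|\le\delta_e/2$. The amplitude at $x=0$ is nonzero, because every $l_e>0$.

Since $\sum p_B+|E|/2=(n+\nu)/2$, Laplace's method gives
$$|Z|=C\,h^{-(n+\nu)/2}e^{\operatorname{Vol}(M)/h}(1+O(h)),\qquad C>0.$$
Substitute this in (1) and use $\chi(M)=\nu-n$. This proves Theorem B. ∎

## 7. Proof of Theorem A

Call a triangulation *tangled* if its dual 4-valent graph has a connected subgraph with at most $2N+2K$ edges and more edges than vertices.

**Lemma 8.** *An untangled triangulation satisfies the last two conditions of $(N,K)$-sparseness. If it is also a minimal ideal triangulation of a hyperbolic manifold with geodesic boundary, then it is sparse.*

*Proof.* Going around an edge of valence $k$ gives a closed non-backtracking walk of length $k$ in the dual graph. Different slots of a tetrahedron use different pairs of faces.

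Suppose hubs occupied two slots of one tetrahedron. Their walks would form a connected subgraph with fewer than $2N$ edges, minimum degree at least 2, and a vertex of degree at least 3. Such a subgraph has more edges than vertices, a contradiction. So the hub walks are disjoint cycles.

The walk of a non-hub edge uses at most two slots in each passage along a hub cycle. Suppose it crosses $t$ ordinary tetrahedra between consecutive passages. This stretch, together with the one or two hub cycles at its ends, forms a subgraph of the same kind with at most $t+2N$ edges. Hence $t\ge2K$, and so $t_e\ge Kw_e$.

Finally, an edge of valence 1 or 2 now lies in distinct tetrahedra. It is thus dual to a 2-cell of the special spine whose boundary passes through at most three true vertices, each once. By [Ma, Proposition 2.3.3], $M$ then has an almost simple spine with fewer true vertices. As $M$ is irreducible, boundary-irreducible and has no essential annuli, [Ma, Theorem 2.2.4] replaces this by a special spine with no more vertices. This contradicts minimality. ∎

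There are $g_n=(4n-1)!!\,3^{2n}$ orientation-reversing gluings of $n$ labelled oriented tetrahedra. The relabelling group $A_4\wr S_n$ acts on them. Put
$$U_n=\frac{g_n}{12^n\,n!}\ge(3n/4)^n.$$
The dual graph of a uniformly random gluing follows the 4-regular configuration model. We use three standard facts [Bo].

- The numbers of $j$-cycles converge to independent Poisson variables of means $3^j/(2j)$.
- The graph is connected with probability tending to 1.
- The expected number of copies of a fixed graph with $v$ vertices and $e$ edges is $O(n^{v-e})$. In particular, a gluing is tangled with probability $O(1/n)$.

**Lemma 9.** *There is $c>0$ such that $|\mathcal H_n|\ge cU_n$ for large $n$.*

*Proof.* Suppose all valences are at least $N'\ge N$. By §6, the triangulation is geometric with edge lengths at most $4\pi/N'$.

Consider adjacent tetrahedra in the universal cover. Represent their vertices by unit spacelike vectors $z_1,z_2,z_3,z_4$ and $z_1,z_2,z_3,z_4'$, and write $z_4'=\sum s_iz_i$. By the local convexity (tilt) criterion [Ko, FP], the triangulation is Kojima's canonical decomposition if $\sum s_i>1$ for all such pairs.

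The $s_i$ depend continuously on the edge lengths. At length zero, $z_4'=2(z_1+z_2+z_3)-z_4$, so $\sum s_i=5$. Thus for a large universal $N'$ the triangulation is canonical. By rigidity it is then determined by the homeomorphism type, exactly as in [HPP]. So each manifold arises from at most $2\cdot12^nn!$ such gluings.

A gluing whose dual graph has girth at least $N'$ has all valences at least $N'$. Connected gluings of this kind have positive limiting probability. ∎

**Lemma 10.** *The connected tangled gluings of $n$ tetrahedra form $O(U_n/n)$ orbits.*

*Proof.* The bound holds for free orbits, because a gluing is tangled with probability $O(1/n)$. Any other connected gluing has an orientation-preserving automorphism $\phi$ of prime order $p\le\max(n,3)$.

Form the connected quotient graph whose vertices are the $\phi$-orbits of tetrahedra and whose half-edges are the $\phi$-orbits of their faces. A half-edge may be paired with itself. There are at most $n/p$ free orbits of tetrahedra, each with four half-edges. By connectedness, a fixed tetrahedron is rotated nontrivially. In that case $p\le3$ and it has two half-edges.

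Thus at most $2n/p+2\le n+2$ half-edges lie outside a spanning tree. There are at most $C^n$ choices for the tree, with its half-edge labels and the rotations of the fixed tetrahedra. There are at most $C^nn^{n/2}$ involutions on the remaining half-edges.

The gluing is recovered from these data and at most $3p$ choices per half-edge. For $p>3$ there are $4n/p$ half-edges, so in all cases this adds a factor of at most $C^n$. Hence, for a larger $C$, there are at most $C^nn^{n/2}=o(U_n/n)$ non-free orbits. ∎

*Proof of Theorem A.* If $M\in\mathcal H_n$ fails (CY), then by Lemma 8 and Theorem B its minimal triangulations are tangled. Since $U_{m+1}/U_m\to\infty$, Lemma 10 bounds the number of such $M$ by
$$\sum_{m\le n}O(U_m/m)=O(U_n/n).$$
Lemma 9 completes the proof. ∎

**Random manifolds.** The model of [PR] is a uniformly random gluing conditioned on the dual graph being simple. This event has positive limiting probability and forces all valences to be at least 3. So Lemma 8 and Theorem B apply with probability tending to 1.

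**One-edge manifolds have density zero.** A $j$-cycle in the dual graph is the walk of an edge of valence $j$ with probability $3^{-j}$. So the probability of having no edge of valence at most $k$ tends to $\exp(-\sum_{j\le k}1/(2j))$, which tends to 0 as $k\to\infty$. Together with the bound on non-free orbits, this shows that one-edge triangulations give $o(U_n)$ elements of $\mathcal H_n$.
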